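\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Cc}{C^\infty_{\mathrm c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Null Energy and Spin of Locally Covariant Quantum Fields}
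\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the averaged null energy condition on Minkowski space for all locally covariant quantum field theories, free or interacting, which have a Bisognano--Wichmann vacuum and a stress tensor.
We relate the null energy to modular Hamiltonians and show that no such theory in four dimensions contains a free massive field of spin greater than one.
\end{abstract}

\maketitle

\section{Introduction}

A locally covariant quantum field theory assigns an algebra to each globally hyperbolic spacetime, subject to quantum causality and the time slice axiom \cite{BFV}.
B\"ar and Ginoux \cite{BG} built such theories from Green-hyperbolic operators.
Their treatment leaves two matters open.
One is positivity of the energy, which the two axioms do not mention.
The other is higher spin: the Buchdahl and Rarita--Schwinger operators are among their examples but are not covered by their fermionic quantization.
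We show that the axioms have strong consequences for both matters, whether or not the theory comes from a linear field equation.

The energy density of a quantum field is not positive \cite{EGJ}.
The \emph{averaged null energy condition} (ANEC) asks that
\[
\int_{-\infty}^{\infty}\la\Psi,T_{ab}(\gamma(v))\Psi\ra\,\dot\gamma^a\dot\gamma^b\,dv\ \ge\ 0
\]
along complete null geodesics $\gamma$.
It is the standard quantum substitute for the pointwise energy conditions of general relativity, see \cite{Fl,KS} for surveys.
On Minkowski space it has been proved for free fields \cite{Kl,WY} and for general theories with a mass gap in two dimensions \cite{V1}.
For interacting theories in higher dimensions there are well-known physical derivations.
They rest on path integrals for reduced density matrices \cite{FLPW}, on the light cone expansion at an interacting ultraviolet fixed point \cite{HKT}, or on conformal invariance \cite{KSD}.
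To our knowledge, no axiomatic proof has been given.
The Wightman axioms alone cannot yield one, see Remark~\ref{rem:sharp}.

Our main result, Theorem~\ref{thm:anec}, derives the ANEC on Minkowski space of any dimension $n\ge3$ from local covariance.
We assume a vacuum representation with the Bisognano--Wichmann property, and a stress tensor which generates the response of the theory to a change of the metric.
We prove that the null integral converges and is nonnegative on an explicit dense space of vectors, which depends on a null plane containing $\gamma$.
If the integral converges for all smooth vectors, then it is nonnegative for all of them (Corollary~\ref{cor:smooth}).
No field equation, operator product expansion or mass gap is used.
As in Verch's spin-statistics theorem \cite{V2}, the decisive input is that one and the same theory lives on different spacetimes.

The method has two further consequences.
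First, under Haag duality, the modular Hamiltonian of a region bounded by a cut of a null plane is given by the null energy (Theorem~\ref{thm:modular}).
This formula was found in \cite{CTT,FLPW}, is the starting point of the proof of the quantum null energy condition in \cite{CF}, and was treated rigorously for the free scalar field in \cite{MTW}.
Second, a theory as above in four dimensions contains no free massive field of spin greater than one (Theorem~\ref{thm:spin}).
The difficulty of coupling the Fierz--Pauli fields \cite{FP} to gravity is classical \cite{AD,Bu}.
Hack and Makedonski \cite{HM} excluded a class of field equations of spin $3/2$, and \cite{AKT} gives a physical argument against spin greater than two.
Our theorem makes no assumption on the form of the coupling.
It is a massive counterpart of the Weinberg--Witten theorem \cite{WW}.

The idea of the proof is as follows.
A perturbation $\lambda f\,du^2$ of the metric with $f\ge0$ narrows the light cones.
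Hence its scattering operator maps one wedge algebra into another, for each small $\lambda>0$.
Modular theory and the maximum principle turn this inclusion into an estimate which is uniform in $\lambda$ and which survives differentiation at $\lambda=0$.
A large boost then converts the smeared stress tensor into the null integral.
The principle that causality and analyticity should imply the ANEC is due to Hartman, Kundu and Tajdini \cite{HKT}.
We also borrow the use of the maximum principle on a half-strip from \cite{MSS} and the use of time delays from \cite{CEMZ}.
For unitaries which fix the vacuum, the relevant analyticity is known from \cite{Bo,LW}.
Our scattering operators do not fix the vacuum.

\section{Locally covariant theories near Minkowski space}

\subsection{Null planes and wedges}

Let $n\ge3$.
On Minkowski space we use the coordinates $u=x^0-x^1$, $v=x^0+x^1$ and $y\in\R^{n-2}$, so that
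\[
\eta=-du\,dv+dy^2,\qquad \mathrm{dV}=\tfrac12\,du\,dv\,dy .
\]
Every complete null geodesic is mapped to a line $v\mapsto(0,v,y)$ by a Poincar\'e transformation.
We put
\[
\Lambda_s(u,v,y):=(e^su,e^{-s}v,y),\qquad j(u,v,y):=(-u,-v,y).
\]

A \emph{profile} is a real function $V$ on $\R^{n-2}$ which is the sum of a constant and a compactly supported smooth function.
The points which are spacelike to the cut $\{u=0,\ v=V(y)\}$ form the two open sets
\[
W'_V:=\Big\{u>0,\ v<\inf_{y'}\big(V(y')+|y-y'|^2/u\big)\Big\},\qquad W_V:=j(W'_{-V}).
\]
In particular, $W:=W_0=\{u<0<v\}$ is the standard wedge.
The set $W'_V$ increases with $V$.
We have $\Lambda_sW'_V=W'_{e^{-s}V}$ and $W'_V+c\,\partial_v=W'_{V+c}$ for $c\in\R$.

\subsection{Relative Cauchy evolution}

Consider the category of oriented and time-oriented globally hyperbolic spacetimes of dimension $n$, with spin structures if fermions are present.
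Its morphisms are the structure preserving isometric embeddings with open and causally convex image.

\begin{definition}
A \emph{locally covariant quantum field theory} is a functor $\A$ from this category to the category of unital $\mathbb Z_2$-graded C$^*$-algebras and injective even unital morphisms, such that the following holds.
\begin{enumerate}[(i)]
\item \textbf{(Quantum causality)} The subalgebras belonging to causally disjoint regions super-commute.
\item \textbf{(Time slice axiom)} An embedding whose image contains a Cauchy hypersurface is mapped to an isomorphism.
\end{enumerate}
\end{definition}

The grading may be trivial.
The functors of \cite{BG}, applied to the Klein--Gordon, Dirac or Proca operator, are examples.
For a double cone $O$ in Minkowski space we write $\A(O)$ for the corresponding subalgebra of $\A(\R^n,\eta)$.

Let $h$ be a smooth symmetric $2$-tensor with compact support $K$.
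If $h$ is small, then $g=\eta+h$ is globally hyperbolic, and its spin structure is identified with the standard one outside $K$.
The sets $N_\pm:=\R^n\setminus J_\mp(K)$ are the same for $\eta$ and $g$.
For both metrics they are causally convex and contain a Cauchy hypersurface.
We therefore have isomorphisms
\[
\iota_\pm:\ \A(\R^n,\eta)\cong\A(N_\pm,\eta)\cong\A(\R^n,g).
\]
Up to the choice of direction, the automorphism $\beta_h:=\iota_+^{-1}\circ\iota_-$ is the \emph{relative Cauchy evolution} of \cite{BFV}.
For a double cone $O\subset N_\pm$, the restriction of $\iota_\pm$ to $\A(O)$ is induced by the inclusion of $O$ in $(\R^n,g)$.
This has two consequences.
\begin{itemize}
\item[(R$_1$)] If $O\subset N_+\cap N_-$, then $\beta_h$ is the identity on $\A(O)$.
\item[(R$_2$)] If $O_-\subset N_-$ and $O_+\subset N_+$ are causally disjoint for $g$, then $\beta_h(\A(O_-))$ super-commutes with $\A(O_+)$.
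\end{itemize}

\subsection{Vacuum and stress tensor}

Scalar products are linear in the second argument, and $\Ad S(A):=SAS^*$.
Let $\pi$ be a representation of $\A(\R^n,\eta)$ on a Hilbert space $\HH$ in which the grading is implemented by a unitary involution $\Gamma$.
For an open set $O$ let $\RR(O)$ be the von Neumann algebra generated by all $\pi(\A(O_1))$, where $O_1$ is a double cone with closure in $O$.
Put $\RR(O)^{\mathrm t}:=\Ad Z(\RR(O))$ with $Z=(1+i\Gamma)/(1+i)$.
A graded algebra super-commutes with $\RR(O)$ if and only if it commutes with $\RR(O)^{\mathrm t}$.
Let $\PP$ be the universal cover of the identity component of the Poincar\'e group.

\begin{definition}\label{def:vacuum}
We call $\pi$ a \emph{vacuum representation} if there are a strongly continuous unitary representation $U$ of $\PP$ commuting with $\Gamma$, and a unit vector $\Omega$ fixed by $U$ and $\Gamma$, with the following properties.
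\begin{itemize}
\item[(V$_1$)] $\Ad U(g)(\RR(O))=\RR(gO)$, and the spectrum of the translations lies in the closed forward cone.
\item[(V$_2$)] $\Omega$ is cyclic and separating for $\M:=\RR(W)$, and the modular operator $\Delta$ and modular conjugation $J$ satisfy
\[
\Delta^{is/2\pi}=U(\Lambda_s),\qquad JU(x)J=U(jx),\qquad J\RR(O)J=\RR(jO)^{\mathrm t}
\]
for all $s\in\R$, all translations $x$ and all open sets $O$.
\end{itemize}
\end{definition}

Property (V$_2$) is the Bisognano--Wichmann property.
It is a theorem for local algebras generated by Wightman fields \cite{BW}.

We write $U_s:=U(\Lambda_s)$, $Y_a:=U(a\,\partial_u)$ and $U(c\,\partial_v)=e^{icP}$.
Then $P\ge0$, $U_s^*PU_s=e^sP$ and $U_s^*Y_aU_s=Y_{ae^{-s}}$.
For $a\in\R$ and a profile $V$ we put
\[
\M^a:=\Ad Y_a(\M)=\RR(\{u<a,\ v>0\}),\qquad \M_V:=\big(\RR(W'_V)^{\mathrm t}\big)' .
\]
By (V$_2$) we have $\M_0=\M$ and $J\M^{-a}J=(\M^a)'$.
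The algebra $\M_V$ decreases when $V$ increases, and
\begin{equation}\label{eq:cov}
\Ad U_s(\M_V)=\M_{e^{-s}V},\qquad \Ad e^{icP}(\M_V)=\M_{V+c}.
\end{equation}
Each $\M_V$ lies between two translates of $\M$, so $\Omega$ is cyclic and separating for it.

Let $H$ be the Hamiltonian.
Let $\D$ be the Fr\'echet space of vectors for which all norms $\|\psi\|_k:=\|(1+H)^k\psi\|$ are finite.
These norms are preserved by $J$ and by translations, and the spectrum condition gives
\begin{equation}\label{eq:boostnorm}
\|U_s\psi\|_k\le e^{k|s|}\|\psi\|_k .
\end{equation}

\begin{definition}\label{def:stress}
A \emph{stress tensor} is a family of continuous Hermitian forms $T_{ab}(x)=T_{ba}(x)$ on $\D$ which transforms under $U$ as a tensor field and has the following property.
For each real, smooth, compactly supported symmetric $2$-tensor $h$ and all small $\lambda>0$ there are unitaries $S_\lambda$ with $\pi\circ\beta_{\lambda h}=\Ad S_\lambda\circ\pi$, such that
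\begin{equation}\label{eq:gen}
\Theta\psi:=\lim_{\lambda\searrow0}\frac{S_\lambda\psi-\psi}{i\lambda}
\end{equation}
exists in $\HH$ for all $\psi\in\D$, and $\Theta=\frac12\int h^{ab}T_{ab}\,\mathrm{dV}$ as a form on $\D$.
\end{definition}

This is the usual definition of the stress tensor as a derivative with respect to the metric, compare \cite[Sec.~4]{BFV}.
The choice of the domain $\D$ amounts to polynomial energy bounds.
By translation covariance, $x\mapsto\la\psi',T_{ab}(x)\psi\ra$ is smooth for $\psi,\psi'\in\D$, and it is bounded together with all its derivatives.
For $h=f\,du^2$ the generator is
\begin{equation}\label{eq:Thetaf}
\Theta_f=\int f\,T_{vv}\,du\,dv\,dy .
\end{equation}

\begin{ex}[Klein--Gordon field]
The Fock representation of the Klein--Gordon field of mass $m>0$ is a vacuum representation, and the Wick ordered stress tensor satisfies Definition~\ref{def:stress}.
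We only indicate the verification, on which nothing below depends.

The automorphism $\beta_{\lambda h}$ is induced by a symplectic map $B_\lambda$ of the one-particle space.
By energy estimates, $B_\lambda$ is differentiable in $\lambda$ on the one-particle vectors in $\D$.
Its anti-linear part is a Hilbert--Schmidt operator \cite{Di,Wa}, which by geometric optics depends smoothly on $\lambda$.
In the polar decomposition $B_\lambda=e^{r_\lambda}w_\lambda$ the quotient $r_\lambda/\lambda$ therefore converges in the Hilbert--Schmidt norm.
One takes for $S_\lambda$ the product of the squeezing operator of $r_\lambda$ and the second quantization of the unitary $w_\lambda$.
The limit \eqref{eq:gen} exists because the particle number is bounded by $H/m$.
It is identified with the stress tensor in \cite[Sec.~4]{BFV}.
\end{ex}

\emph{From now on we fix a locally covariant quantum field theory with a vacuum representation and a stress tensor.}

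\subsection{Time delay}

Let $f\in\Cc(\R^n)$ be real with support in $\{|u|<a\}$, and put
\[
V_f(y):=\int f(u,0,y)\,du .
\]

\begin{prop}\label{prop:delay}
Let $S_\lambda$ be the unitaries belonging to $h=f\,du^2$, and let $\delta>0$.
Then, for all sufficiently small $\lambda>0$,
\[
\Ad S_\lambda(\M^{-a})\subset\Ad Y_a\big(\M_{\lambda(V_f-\delta)}\big).
\]
\end{prop}

\begin{proof}
Along a future-directed causal curve of $g_\lambda=\eta+\lambda f\,du^2$ we have
\[
\dot u\ge0,\qquad \rho:=\dot v-\lambda f\dot u\ge0,\qquad |\dot y|^2\le\rho\,\dot u .
\]
Suppose that such a curve starts in $\{u<-a,\ v>0\}$ and reaches a point $(a,v_1,y_1)$.
We claim that
\begin{equation}\label{eq:delay}
v_1\ge\lambda\big(V_f(y_1)-C\sqrt\lambda\big)
\end{equation}
with $C$ depending only on $f$ and $a$.

Put $b:=2a\sup|f|$.
The claim is clear if $v_1\ge\lambda b$, so let $v_1<\lambda b$.
Consider the part of the curve from $u=-a$ to the given point.
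It starts at a positive value of $v$, and $\int|f|\dot u\le b$.
Hence $\int\rho\le2\lambda b$, and $|v|\le2\lambda b$ along this part.
By the Cauchy--Schwarz inequality, $\int|\dot y|\le(4ab\lambda)^{1/2}$.
Thus $f(u,v,y)=f(u,0,y_1)+O(\sqrt\lambda)$ along this part, and \eqref{eq:delay} follows from $v_1\ge\lambda\int f\dot u$.

For $u>a$ the metric is $\eta$, so the curve continues in the set $\{v\ge v_1+|y-y_1|^2/(u-a)\}$.
If $C\sqrt\lambda\le\delta$, it never meets $W'_{\lambda(V_f-\delta)}+a\,\partial_u$.
No causal curve runs the other way, since $\dot u\ge0$.
Therefore
\[
\{u<-a,\ v>0\}\subset N_-\qquad\text{and}\qquad W'_{\lambda(V_f-\delta)}+a\,\partial_u\subset N_+
\]
are causally disjoint for $g_\lambda$.
We apply (R$_2$) to the double cones in these sets and take weak closures.
\end{proof}

\section{Null energy}

\subsection{A space of vectors}

Let $X$ be a self-adjoint operator affiliated with $\RR(O)$, where $O$ is bounded, such that $\Omega$ lies in the domain of all powers of $X$.
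Let $\varphi\in\Cc(\PP)$ be real.
We call
\[
\xi=U(\varphi)X\Omega,\qquad U(\varphi):=\int_\PP\varphi(g)U(g)\,dg,
\]
a \emph{local vector}.
It is \emph{localized in $W$} if the closure of $\supp(\varphi)\cdot O$ lies in $W$.

\begin{definition}
The space $\D_W$ consists of all finite sums
\begin{equation}\label{eq:Psi}
\Psi=\sum_l\int_\R\gamma_l(\sigma)\,U_\sigma\xi_l\,d\sigma ,
\end{equation}
where the $\xi_l$ are local vectors localized in $W$ and $\gamma_l(\sigma)=c_le^{-d_l\sigma^2}$ with $c_l\in\C$, $d_l>0$.
\end{definition}

Let $\HH^\infty\subset\D$ be the Fr\'echet space of smooth vectors of $U$.
The boosts grow at most exponentially on it, so $\D_W\subset\HH^\infty$.

\begin{lemma}\label{lem:dense}
The space $\D_W$ is dense in $\HH^\infty$, and hence in $\HH$.
\end{lemma}

\begin{proof}
This is the Reeh--Schlieder argument.
Let $L$ be a continuous linear functional on $\HH^\infty$ which vanishes on $\D_W$.
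Letting the Gaussian tend to the delta function, we see that $L$ vanishes on local vectors localized in $W$.
Let $\xi$ be any local vector.
The function $x\mapsto L(U(x)\xi)$ is polynomially bounded, its Fourier transform is supported in a closed convex proper cone, and it vanishes on an open set.
Hence it is zero.
The vectors $X\Omega$ are total in $\HH$, and $U(\varphi):\HH\to\HH^\infty$ is continuous.
Thus $L\circ U(\varphi)=0$ for all $\varphi$, which implies $L=0$.
\end{proof}

For $\Psi$ as in \eqref{eq:Psi} we put
\[
\Psi(z):=\sum_l\int_\R\gamma_l(\sigma-z)\,U_\sigma\xi_l\,d\sigma=\Delta^{iz/2\pi}\Psi .
\]
By \eqref{eq:boostnorm} this is an entire function with values in $\D$, and $\Psi(s+i\theta)=U_s\Psi(i\theta)$.

\begin{lemma}\label{lem:approx}
Let $\Psi\in\D_W$ and $a>0$.
For $s\ge0$ there are $A_s\in\M^{-a}$ and $B_s\in(\M^a)'$ with norms $O(e^{s/4})$ such that the four vectors
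\[
A_s\Omega-\Psi(s+i\pi),\quad A_s^*\Omega-J\Psi(s),\quad B_s^*\Omega-\Psi(s-i\pi),\quad B_s\Omega-J\Psi(s)
\]
are $O(e^{-Ns})$ in each norm $\|\cdot\|_k$, for every $N$.
\end{lemma}

\begin{proof}
It suffices to treat one summand in \eqref{eq:Psi}, with $\xi=U(\varphi)X\Omega$.
Put $r:=e^{s/4}$, $X_r:=X\,1_{[-r,r]}(X)$ and
\[
Q_s:=\int_\PP\varphi(g)\,\Ad U(g)(X_r)\,dg .
\]
This operator is self-adjoint and has norm $O(e^{s/4})$.
Since $\|(X-X_r)\Omega\|\le r^{-N}\|X^{N+1}\Omega\|$, the norms $\|Q_s\Omega-\xi\|_k$ decay faster than any exponential.

There is $\sigma_0$ such that $\Lambda_\sigma$ maps $\supp(\varphi)\cdot O$ into $\{u<-a,\ v>0\}$ for all $\sigma\ge\sigma_0$.
For $z\in\{s,s+i\pi\}$ we define
\[
A(z):=\int_{\sigma_0}^\infty\gamma(\sigma-z)\,\Ad U_\sigma(Q_s)\,d\sigma\ \in\ \M^{-a}.
\]
Its norm is $O(e^{s/4})$.
By \eqref{eq:boostnorm}, the norm $\|A(z)\Omega-\Psi(z)\|_k$ is at most
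\[
\|Q_s\Omega-\xi\|_k\int_\R|\gamma(\sigma-z)|e^{k|\sigma|}d\sigma+\|\xi\|_k\int_{-\infty}^{\sigma_0}|\gamma(\sigma-z)|e^{k|\sigma|}d\sigma ,
\]
which decays faster than any exponential.
The same bound holds for the difference between $A(z)^*\Omega$ and $\int_\R\overline{\gamma(\sigma-z)}\,U_\sigma\xi\,d\sigma$.
The closed anti-linear operator $J\Delta^{1/2}$ fixes each $U_\sigma Q_s\Omega$, hence each $U_\sigma\xi$.
So the last integral equals $J\Delta^{1/2}\Psi(z)=J\Psi(z-i\pi)$.
We take $A_s:=A(s+i\pi)$ and $B_s:=JA(s)J$.
\end{proof}

\subsection{Positivity from causality}

The next result is the core of the paper.

\begin{thm}\label{thm:core}
Let $a>0$.
Let $S_\lambda$, $0<\lambda\le\lambda_0$, be any unitaries such that the limit $\Theta\psi$ in \eqref{eq:gen} exists for all $\psi\in\D$ and such that
\[
\Ad S_\lambda(\M^{-a})\subset\M^a .
\]
Then, for every $\Psi\in\D_W$, the limit
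\[
\lim_{s\to\infty}e^{-s}\la U_s\Psi,\Theta\,U_s\Psi\ra
\]
exists and lies in $[0,\infty)$.
\end{thm}

\begin{proof}
Put $D_\lambda:=(S_\lambda-1)/\lambda$.
These operators are pointwise bounded on the Fr\'echet space $\D$.
By the Banach--Steinhaus theorem there are $C$ and $k$ with
\begin{equation}\label{eq:BS}
\|D_\lambda\psi\|\le C\|\psi\|_k\qquad\text{for all }\psi\in\D .
\end{equation}
Here and below, constants do not depend on $\lambda$ or $s$.
In particular, $\Theta:\D\to\HH$ is continuous.
Unitarity of $S_\lambda$ shows that $\Theta$ is symmetric and that
\begin{equation}\label{eq:diss}
\Re\la\psi,D_\lambda\psi\ra\le0\qquad\text{for all }\psi\in\HH .
\end{equation}
Consider the entire functions
\[
F_\lambda(z):=\la\Psi(\bar z),D_\lambda\Psi(z)\ra,\qquad E(z):=\la\Psi(\bar z),\Theta\Psi(z)\ra .
\]
Then $F_\lambda\to iE$ pointwise, and $E$ is real on $\R$.
We estimate $\Re F_\lambda$ on the boundary of the half-strip
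\[
\Sigma:=\{s+i\theta\mid s\ge0,\ 0\le\theta\le\pi\}.
\]
On the lower edge we have $\Re F_\lambda\le0$ by \eqref{eq:diss}.
On the left edge we have $|F_\lambda|\le C$ by \eqref{eq:BS}.

Causality enters on the upper edge.
Let $A\in\M^{-a}$ and $B\in(\M^a)'$.
Both $A$ and $S_\lambda AS_\lambda^*$ commute with $B$, so that
\[
\la B^*\Omega,A\Omega\ra=\la A^*\Omega,B\Omega\ra,\qquad
\la B^*\Omega,S_\lambda AS_\lambda^*\Omega\ra=\la S_\lambda A^*S_\lambda^*\Omega,B\Omega\ra .
\]
In the second identity we replace $S_\lambda^*\Omega$ by $\Omega$, using $\|S_\lambda^*\Omega-\Omega\|=\|\Omega-S_\lambda\Omega\|\le C\lambda$.
We then subtract the first identity and divide by $\lambda$.
This gives
\begin{equation}\label{eq:crossing}
\big|\la B^*\Omega,D_\lambda A\Omega\ra-\la D_\lambda A^*\Omega,B\Omega\ra\big|\le C\|A\|\,\|B\| .
\end{equation}
We insert the operators $A_s$ and $B_s$ of Lemma~\ref{lem:approx}.
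The norms $\|\cdot\|_k$ of $\Psi(s\pm i\pi)$ and $J\Psi(s)$ are $O(e^{ks})$, while the errors in that lemma decay faster than any exponential.
By \eqref{eq:BS}, these errors therefore contribute a bounded amount, and we obtain
\begin{equation}\label{eq:upper}
\big|F_\lambda(s+i\pi)-\la D_\lambda J\Psi(s),J\Psi(s)\ra\big|\le Ce^{s/2}.
\end{equation}
By \eqref{eq:diss} it follows that $\Re F_\lambda(s+i\pi)\le Ce^{s/2}$.

The harmonic function
\begin{equation}\label{eq:barrier}
b(z):=\Re\,e^{(z-i\pi/2)/2}
\end{equation}
lies between $e^{s/2}/\sqrt2$ and $e^{s/2}$ on $\Sigma$.
We have shown that $\Re F_\lambda-Cb\le0$ on $\partial\Sigma$ for a suitable $C$.
For fixed $\lambda$ the function $F_\lambda$ is bounded on $\Sigma$, because $\|D_\lambda\|\le2/\lambda$ and $\|\Psi(z)\|$ depends only on $\Im z$.
The Phragm\'en--Lindel\"of principle yields $\Re F_\lambda\le Cb$ on all of $\Sigma$.
Since $C$ does not depend on $\lambda$, we may let $\lambda\to0$ and find
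\[
\Im E\ge-Ce^{s/2}\quad\text{on }\Sigma .
\]
Letting $\lambda\to0$ in \eqref{eq:upper} and using the symmetry of $\Theta$, we also get $|\Im E(s+i\pi)|\le Ce^{s/2}$.
Lemma~\ref{lem:harmonic} now shows that $e^{-s}E(s)$ has a finite nonnegative limit.
\end{proof}

\subsection{The averaged null energy condition}

\begin{thm}\label{thm:anec}
Let a locally covariant quantum field theory with a vacuum representation and a stress tensor be given.
Let $\Psi\in\D_W$, and let $\chi\in\Cc(\R)$ be real with $\chi(0)=1$.
Then the limit
\begin{equation}\label{eq:anec}
\E_\Psi(y):=\lim_{R\to\infty}\int_\R\chi(v/R)\,\la\Psi,T_{vv}(0,v,y)\Psi\ra\,dv
\end{equation}
exists in $C^\infty(\R^{n-2})$ and does not depend on $\chi$.
It satisfies
\[
\E_\Psi(y)\ge0\quad\text{for all }y,\qquad \int\E_\Psi(y)\,dy\le\la\Psi,P\Psi\ra .
\]
\end{thm}

\begin{proof}
Let $f$, $a$ and $S_\lambda$ be as in Proposition~\ref{prop:delay}, and let $c>-\inf V_f$.
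We apply that proposition with $\delta=c+\inf V_f$, so that $V_f-\delta\ge-c$.
By \eqref{eq:cov}, the unitaries $e^{i\lambda cP}S_\lambda$ satisfy the assumptions of Theorem~\ref{thm:core}.
Their generator is $\Theta_f+cP$.
Since $U_s^*PU_s=e^sP$, the limit
\[
\alpha(f):=\lim_{s\to\infty}e^{-s}\la U_s\Psi,\Theta_fU_s\Psi\ra
\]
exists and is at least $-c\la\Psi,P\Psi\ra$.
It is linear in $f$ by \eqref{eq:Thetaf}.
Applying the same argument to $-f$, we get
\begin{equation}\label{eq:twosided}
\inf V_f\cdot\la\Psi,P\Psi\ra\le\alpha(f)\le\sup V_f\cdot\la\Psi,P\Psi\ra .
\end{equation}
In particular, $\alpha(f)$ depends only on $V_f$.

Write $t(x):=\la\Psi,T_{vv}(x)\Psi\ra$ and $R=e^s$.
Covariance means $U_s^*T_{vv}(u,v,y)U_s=R^2\,T_{vv}(u/R,Rv,y)$, hence
\[
e^{-s}\la U_s\Psi,\Theta_fU_s\Psi\ra=\int f(u,v/R,y)\,t(u/R,v,y)\,du\,dv\,dy .
\]
We choose
\begin{equation}\label{eq:product}
f(u,v,y)=\chi_0(u)\chi(v)V(y),
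\end{equation}
where $V\in\Cc(\R^{n-2})$ is real and $\chi_0\in\Cc(\R)$ is real and even with integral $1$.
Then $V_f=V$.
Since $\partial_u^2t$ is bounded, $\int\chi_0(u)\,t(u/R,v,y)\,du=t(0,v,y)+O(R^{-2})$ uniformly.
The variable $v$ ranges over an interval of length $O(R)$.
If $I_R(y)$ denotes the integral in \eqref{eq:anec}, we conclude that
\begin{equation}\label{eq:weak}
\lim_{R\to\infty}\int V(y)I_R(y)\,dy=\alpha(f).
\end{equation}
By \eqref{eq:twosided}, $I_R$ converges in the sense of distributions to a positive measure of mass at most $\la\Psi,P\Psi\ra$, and this measure does not depend on $\chi$.

It remains to show that $(I_R)_{R\ge1}$ is bounded in $C^\infty(\R^{n-2})$.
Regard $\Psi=\Psi_\varphi$ in \eqref{eq:Psi} as a linear function of the tuple $\varphi=(\varphi_l)$ of test functions on $\PP$, with their supports in fixed compact sets.
Let $I_R^{\varphi',\varphi}$ be defined like $I_R$, with the matrix element between $\Psi_{\varphi'}$ and $\Psi_\varphi$.
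Let $V$ have its support in a fixed closed ball.
By \eqref{eq:weak} and polarization, the continuous trilinear forms $(\varphi',\varphi,V)\mapsto\int V I_R^{\varphi',\varphi}dy$ on a product of Fr\'echet spaces are pointwise bounded.
Hence they are bounded by $C\|\varphi'\|_{C^k}\|\varphi\|_{C^k}\|V\|_{C^k}$ for some $C$ and $k$.

Translations in $y$ commute with $U_\sigma$.
So a derivative of $I_R^{\varphi',\varphi}$ in $y$ can be moved to $\varphi'$ and $\varphi$ without enlarging their supports.
Thus each derivative of $I_R$ is bounded, uniformly in $R$, as a distribution of the same order $k$ on the ball.
The Sobolev embedding theorem completes the proof.
\end{proof}

The restriction to $\D_W$ concerns the convergence of the integral rather than its sign.

\begin{cor}\label{cor:smooth}
Fix $y$ and $\chi$.
If the limit \eqref{eq:anec} exists for all $\Psi\in\HH^\infty$, then it is nonnegative for all $\Psi\in\HH^\infty$.
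\end{cor}

\begin{proof}
By the Banach--Steinhaus theorem, the limit is a continuous quadratic form on $\HH^\infty$.
It is nonnegative on the dense subspace $\D_W$.
\end{proof}

\subsection{Modular Hamiltonians}

Let $V\ge0$ be a profile and let $\Delta_V$ be the modular operator of $\M_V$.
By \eqref{eq:cov}, the inclusion $\M_V\subset\M$ is half-sided modular, as was observed in \cite{CTT}.
Let $P_V\ge0$ be its generator, see Theorem~\ref{thm:hsm}.
Thus $2\pi P_V$ is the difference of the modular Hamiltonians $-\log\Delta$ and $-\log\Delta_V$.
We have $P_1=P$ and, by \eqref{eq:cov},
\begin{equation}\label{eq:flow}
\M_{rV}=\Ad e^{irP_V}(\M)\qquad\text{for }r\ge0 .
\end{equation}

\begin{lemma}\label{lem:PV}
The operators $P_V$ and $P$ commute strongly, and $0\le P_V\le(\sup V)P$.
In particular, $P_V:\D\to\HH$ is continuous.
\end{lemma}

\begin{proof}
For $r>0$, the algebra $\M_{r(V+1)}$ is obtained from $\M$ by conjugation with $e^{irP_{V+1}}$, and also by conjugation with $e^{irP}e^{irP_V}$.
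Both unitaries fix $\Omega$.
We compute the modular group of this algebra in both ways and put $\tau=r(1-e^{-s})$.
This gives
\[
e^{i\tau P_{V+1}}=e^{irP}e^{i\tau P_V}e^{-irP}e^{i\tau P}\qquad\text{for all }r>\max(\tau,0).
\]
The left hand side does not depend on $r$.
Hence $e^{i\tau P_V}$ commutes with the group generated by $P$.

Let $c=\sup V$ and let $Q$ be the closure of $cP-P_V$.
Then
\[
\Ad e^{iQ}(\M)=\Ad e^{-iP_V}(\M_c)\subset\Ad e^{-iP_V}(\M_V)=\M .
\]
Remark~\ref{rem:converse} shows that $Q\ge0$.
\end{proof}

\begin{thm}\label{thm:modular}
Let $\Psi\in\D_W$ and $0\le V\in\Cc(\R^{n-2})$.
\begin{enumerate}[(i)]
\item We have $\la\Psi,P_V\Psi\ra\le\int V\E_\Psi\,dy$.
\item Equality holds if Haag duality holds for the cut, that is, if $\M_V=\RR(W_V)$.
\item In all cases, $\int\E_\Psi\,dy=\la\Psi,P\Psi\ra$.
\end{enumerate}
\end{thm}

\begin{proof}
To show (i), let $f$ be as in \eqref{eq:product} and let $\delta>0$.
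By Proposition~\ref{prop:delay}, \eqref{eq:flow} and Lemma~\ref{lem:PV}, the unitaries
\[
Y_a\,e^{-i\lambda P_V}e^{i\lambda\delta P}\,Y_{-a}\,S_\lambda
\]
satisfy the assumptions of Theorem~\ref{thm:core}.
Their generator is $\Theta_f+\delta P-Y_aP_VY_{-a}$.
As $s\to\infty$,
\[
e^{-s}\la U_s\Psi,Y_aP_VY_{-a}U_s\Psi\ra=\la Y_{-ae^{-s}}\Psi,P_VY_{-ae^{-s}}\Psi\ra\longrightarrow\la\Psi,P_V\Psi\ra .
\]
Hence $\alpha(f)+\delta\la\Psi,P\Psi\ra\ge\la\Psi,P_V\Psi\ra$.
We let $\delta\to0$ and use \eqref{eq:weak}.

Under the assumption of (ii), property (V$_2$) gives $J\M_VJ=\RR(W'_{-V})^{\mathrm t}=\M_{-V}'$.
Theorem~\ref{thm:hsm} gives $J\M_VJ=\Ad e^{-iP_V}(\M')$.
So \eqref{eq:flow} holds for $r=-1$, and by \eqref{eq:cov} for all $r<0$.
We can now repeat the proof of (i) with $-f$ and $-P_V$ in place of $f$ and $P_V$.
This yields the opposite inequality.

For (iii) choose an increasing sequence $V_l\in\Cc(\R^{n-2})$ with $0\le V_l\le1$ and $V_l=1$ on the ball of radius $l$.
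The sets $W'_{V_l}$ exhaust $W'_1$, so the algebras $\M_{V_l}'$ increase and generate $\M_1'$.
By Lemma~\ref{lem:limit} and \eqref{eq:hsm}, the unitary groups generated by $P_{V_l}$ converge strongly to the one generated by $P$.
The spectral measures in the vector $\Psi$ therefore converge weakly.
Together with (i) this gives
\[
\la\Psi,P\Psi\ra\le\liminf_l\la\Psi,P_{V_l}\Psi\ra\le\int\E_\Psi\,dy .
\]
The reverse inequality is part of Theorem~\ref{thm:anec}.
\end{proof}

\section{Fields of higher spin}

In this section $n=4$.
We show that the ANEC restricts the free fields which a locally covariant theory can contain.

\subsection{Free fields and their form factors}

Let $D$ be the representation of $\mathrm{SL}(2,\C)$ on the symmetric power $\mathrm{Sym}^N\C^2$, equipped with its standard scalar product.

\begin{definition}
The vacuum representation \emph{contains a free field of mass $m>0$ and spin $N/2$} if there is a tempered field $\phi$, with test functions in $\mathcal S(\R^4,\mathrm{Sym}^N\C^2)$, which has the following properties.
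It is defined, together with its adjoint $\phi^*$, on the space $\D_\phi\subset\HH$ generated from $\Omega$ by polynomials in $\phi$ and $\phi^*$, and
\begin{enumerate}[(i)]
\item $\phi$ is covariant under $U$ and $D$, and $\phi(f)\Omega\ne0$ for some $f$;
\item $\phi$ solves the Klein--Gordon equation of mass $m$;
\item the commutator of $\phi(f')^*$ and $\phi(f)$ if $N$ is even, and their anti-commutator if $N$ is odd, is a multiple of the identity;
\item if $f$ is supported in a double cone $O$, the real and imaginary parts of $\phi(f)$ are restrictions of self-adjoint operators affiliated with $\RR(O)$.
\end{enumerate}
\end{definition}

The space $\D_\phi$ need not be dense, so the theory may contain other fields.
By translation covariance, $\D_\phi\subset\D$.
The usual free fields of mass $m$ and spin $N/2$, such as the massive Rarita--Schwinger and Fierz--Pauli fields, yield a field $\phi$ of this kind after applying a differential operator with constant coefficients.

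We parametrize the positive mass shell by $\kappa=p^0-p^1>0$ and $\zeta=p^2+ip^3$.
The invariant measure is $d\mu=\kappa^{-1}d\kappa\,d^2\zeta$.
The Hermitian matrix representing $p$ factorizes as
\[
\begin{pmatrix}p^0-p^1&\bar\zeta\\ \zeta&p^0+p^1\end{pmatrix}=m\,L_pL_p^*,\qquad
L_p:=\frac1{\sqrt{m\kappa}}\begin{pmatrix}\kappa&0\\ \zeta&m\end{pmatrix}\in\mathrm{SL}(2,\C).
\]
Let $\HH_1$ be the closure of the space of vectors $\phi(f)\Omega$.
We identify $\phi(f)\Omega$ with the restriction $\psi$ of the Fourier transform of $f$ to the positive mass shell.
Covariance and Schur's lemma determine the scalar product up to a factor.
After normalizing $\phi$ it is given by
\[
\|\psi\|^2=\int|\tilde\psi|^2d\mu,\qquad \tilde\psi(p):=D(L_p)^{-1}\psi(p).
\]
An element $A\in\mathrm{SL}(2,\C)$ with Lorentz transformation $\Lambda$ acts by $(U(A)\psi)(p)=D(A)\psi(\Lambda^{-1}p)$, and $P$ acts by multiplication with $\kappa/2$.
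The smooth vectors in $\HH_1$ are the Schwartz functions on the mass shell.

The following argument is familiar from the description of the Borchers class of a free field \cite{Ep}.

\begin{lemma}\label{lem:poly}
There are matrix-valued polynomials $M_{ab}(p',p)$ such that
\[
\la\psi',T_{ab}(0)\psi\ra-\la\psi',\psi\ra\la\Omega,T_{ab}(0)\Omega\ra=\iint\psi'(p')^*M_{ab}(p',p)\psi(p)\,d\mu(p')\,d\mu(p)
\]
for all Schwartz functions $\psi,\psi'$ on the mass shell.
\end{lemma}

\begin{proof}
If $h$ is supported spacelike to a double cone $O$, then by (R$_1$) the unitaries $S_\lambda$ commute with $\RR(O)$, and hence with the operators affiliated with it.
We differentiate at $\lambda=0$.
It follows that $T:=T_{ab}(0)$ commutes with $\phi(f)$ and $\phi(f)^*$, as a form on $\D_\phi$, whenever $f$ has compact support spacelike to the origin.

Put $A=\phi(f')^*$, $B=\phi(f)$ and $\epsilon=(-1)^N$, so that $AB-\epsilon BA$ is a scalar.
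Writing $\la\cdot\ra$ for vacuum expectation values, we define
\[
C(f',f):=\la ATB\ra-\la ABT\ra-\epsilon\la TBA\ra+\epsilon\la BTA\ra .
\]
This vanishes if $T$ commutes with $B$.
If $T$ commutes with $A$, it equals $\la T(AB-\epsilon BA)\ra-\la(AB-\epsilon BA)T\ra=0$.

The kernel $C(x',x)$ is thus a tempered distribution which solves the Klein--Gordon equation in each variable and vanishes when either variable is spacelike to the origin.
Its Cauchy data on $\{x'^0=x^0=0\}$ are supported at the origin.
Hence $C$ is a finite linear combination of derivatives of $G(x')G(x)$, where $G$ is the difference of the two causal fundamental solutions.
Its Fourier transform on the product of two mass shells is therefore a polynomial times the invariant measure.

We can represent $\psi$ and $\psi'$ by test functions whose Fourier transforms vanish on the negative mass shell.
Then $A\Omega=0$ and $B^*\Omega=0$, so that $C(f',f)=\la ATB\ra-\la AB\ra\la T\ra$.
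\end{proof}

\subsection{The bound on the spin}

\begin{thm}\label{thm:spin}
Let a four-dimensional locally covariant quantum field theory have a vacuum representation and a stress tensor.
If the representation contains a free field of positive mass and spin $N/2$, then $N\le2$.
\end{thm}

\begin{proof}
For a null vector $k$ put $M_k:=k^ak^bM_{ab}$.
The vacuum expectation value of $T_{ab}$ is a multiple of $\eta_{ab}$, so $M_k$ is the kernel of $k^ak^bT_{ab}(0)$ on $\HH_1$.
Let $\ell=\partial_v$.
For $p=(\kappa,\zeta)$ and $p'=(\kappa,\zeta')$ we put
\[
K(\kappa,\zeta',\zeta):=D(L_{p'})^*M_\ell(p',p)D(L_p).
\]
For fixed $\kappa$ this is a polynomial in the real and imaginary parts of $\zeta$ and $\zeta'$, because $p^0+p^1=(|\zeta|^2+m^2)/\kappa$.
We first show that it is a positive multiple of the identity.

Schwartz functions on the mass shell vanish to infinite order at $\kappa=0$.
By Lemma~\ref{lem:poly}, $\la\psi',T_{vv}(0,v,y)\psi\ra$ is therefore a Schwartz function of $(v,y)$ which depends continuously on the smooth vectors $\psi,\psi'\in\HH_1$.
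Let $\E_{\psi',\psi}(y)$ be its integral over $v$.
By (iv), each vector $U(\varphi)\phi(f)\Omega$ with $f\in\Cc$ is a linear combination of local vectors.
The proof of Lemma~\ref{lem:dense} shows that $\D_W\cap\HH_1$ is dense in the space of smooth vectors of $\HH_1$.
Hence Theorems~\ref{thm:anec} and \ref{thm:modular} give
\begin{equation}\label{eq:oneparticle}
\E_{\psi,\psi}\ge0,\qquad \int\E_{\psi,\psi}\,dy=\la\psi,P\psi\ra
\end{equation}
for all Schwartz functions $\psi$.

For $q\in\R^2=\C$, Fourier inversion yields
\[
\int e^{iq\cdot y}\E_{\psi',\psi}(y)\,dy=c\int\tilde\psi'(\kappa,\zeta+q)^*K(\kappa,\zeta+q,\zeta)\,\tilde\psi(\kappa,\zeta)\,\kappa^{-1}d\mu
\]
with $c=2(2\pi)^3$.
By \eqref{eq:oneparticle} and the Cauchy--Schwarz inequality, the modulus of the left hand side is at most $\|P^{1/2}\psi'\|\,\|P^{1/2}\psi\|$.
Concentrating $\tilde\psi$ at $(\kappa,\zeta)$ and $\tilde\psi'$ at $(\kappa,\zeta+q)$, we find $c\|K\|\le\kappa^2/2$.
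So, for fixed $\kappa$, the polynomial $K$ is bounded and hence constant.
The case $q=0$ and the equality in \eqref{eq:oneparticle} determine the constant:
\begin{equation}\label{eq:K}
K(\kappa,\zeta',\zeta)=\frac{\kappa^2}{2c}\cdot\mathrm{id}.
\end{equation}

Now we compare \eqref{eq:K} with rotational covariance.
Take $\kappa=m$, $\zeta=0$ and $\zeta'=m$.
Then $p$ is at rest, $L_p$ is the identity, and \eqref{eq:K} reads
\[
M_\ell(p',p)=\frac{m^2}{2c}\,D(X),\qquad X:=(L_{p'}^*)^{-1}=\begin{pmatrix}1&-1\\0&1\end{pmatrix}.
\]
Let $R_\theta$ be the rotation by the angle $\theta$ about the spatial part of $p'$, and let $r_\theta\in\mathrm{SU}(2)$ be its lift.
Since $R_\theta$ fixes $p$ and $p'$, covariance of the stress tensor implies
\[
M_{R_\theta\ell}(p',p)=\frac{m^2}{2c}\,D(r_\theta Xr_\theta^{-1}).
\]
The left hand side is quadratic in $R_\theta\ell$, so it is a trigonometric polynomial in $\theta$ of degree at most $2$.

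Choose a basis of $\C^2$ in which $r_\theta=\mathrm{diag}(e^{i\theta/2},e^{-i\theta/2})$.
The matrix $X$ is not diagonalizable, so it has an off-diagonal entry $x\ne0$ in this basis.
The corresponding entry of $r_\theta Xr_\theta^{-1}$ is $xe^{\pm i\theta}$.
Hence a corner entry of $D(r_\theta Xr_\theta^{-1})$ is $x^Ne^{\pm iN\theta}$.
This forces $N\le2$.
\end{proof}

The last step is a form of the angular condition of current algebra at infinite momentum \cite{DG}.

\begin{rem}\label{rem:sharp}
Apart from \eqref{eq:oneparticle}, the proof uses only that $T_{ab}$ is covariant and local relative to $\phi$.
The Wick ordered Belinfante tensor of the free massive field of spin $2$ has these two properties.
It generates the translations, which gives the equality in \eqref{eq:oneparticle}.
It must therefore violate the ANEC in some one-particle state.
Hence the ANEC does not follow from the Wightman axioms and the existence of a conserved energy-momentum density.
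\end{rem}

\begin{rem}
The spins $0$, $1/2$ and $1$ allowed by Theorem~\ref{thm:spin} are those of the Klein--Gordon, Dirac and Proca theories of \cite{BG}.
The theorem does not exclude composite particles of higher spin, whose form factors need not be polynomials.
Nor does it apply to theories defined only on Einstein spacetimes, because the metrics $\eta+\lambda f\,du^2$ are in general not Einstein.
\end{rem}

\appendix
\section{Harmonic functions and modular inclusions}

\subsection{Harmonic functions on a half-strip}

As before, $\Sigma=\{s+i\theta\mid s\ge0,\ 0\le\theta\le\pi\}$.

\begin{lemma}\label{lem:harmonic}
Let $E$ be an entire function which is real on $\R$.
Suppose that $\Im E\ge-Ce^{s/2}$ on $\Sigma$ and that $|\Im E(s+i\pi)|\le Ce^{s/2}$ for $s\ge0$.
Then there is $\alpha\ge0$ with $E(s)=\alpha e^s+O(e^{s/2})$ as $s\to\infty$.
\end{lemma}

\begin{proof}
Put $w:=\Im E$.
On $\partial\Sigma$ we have $|w|\le C'b$, with the positive harmonic function $b$ from \eqref{eq:barrier}.
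The Poisson integral $w_0$ of the boundary values of $w$ therefore converges and satisfies $|w_0|\le C'b$.
The harmonic function $w_1:=w-w_0$ is continuous on $\Sigma$, vanishes on $\partial\Sigma$ and satisfies $w_1\ge-C''e^{s/2}$.
Its sine expansion has the form
\[
w_1=\sum_{k\ge1}a_k\sinh(ks)\sin(k\theta).
\]
We integrate against the nonnegative functions $k\sin\theta\pm\sin(k\theta)$ and obtain
\[
ka_1\sinh s\pm a_k\sinh(ks)\ge-C_ke^{s/2}.
\]
Letting $s\to\infty$, we get $a_k=0$ for $k\ge2$ and $a_1\ge0$.
So $w=\alpha e^s\sin\theta+O(e^{s/2})$ with $\alpha=a_1/2$.
Since $w$ is odd in $\theta$, this holds for $|\theta|\le\pi$.
The interior gradient estimate for harmonic functions gives
\[
E'(s)=\partial_\theta w|_{\theta=0}=\alpha e^s+O(e^{s/2})
\]
for $s\ge1$.
The assertion follows by integration.
\end{proof}

\subsection{Half-sided modular inclusions}

Let $\N\subset\M$ be von Neumann algebras with a common cyclic and separating vector $\Omega$.
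Let $\Delta$ and $J$ belong to $\M$, and put $U_s=\Delta^{is/2\pi}$.
The inclusion is \emph{half-sided modular} if $\Ad U_s(\N)\subset\N$ for all $s\le0$.

\begin{thm}[{\rm H.-W.~Wiesbrock \cite{Wi}, H.~Araki and L.~Zsid\'o \cite{AZ}}]\label{thm:hsm}
For a half-sided modular inclusion there is a unique self-adjoint operator $Q$, its \emph{generator}, with
\begin{equation}\label{eq:hsm}
\Delta_\N^{is/2\pi}U_{-s}=e^{i(1-e^{-s})Q}\qquad\text{for all }s\in\R .
\end{equation}
It satisfies $Q\ge0$, $Q\Omega=0$, $U_s^*QU_s=e^sQ$, $JQJ=Q$ and $\N=\Ad e^{iQ}(\M)$.
The operator $2\pi Q$ is the closure of $\log\Delta_\N-\log\Delta$.
\end{thm}

\begin{rem}\label{rem:converse}
Let $Q$ be self-adjoint with $Q\Omega=0$ and $U_s^*QU_s=e^sQ$, and suppose that $\N:=\Ad e^{iQ}(\M)\subset\M$.
Then $Q\ge0$.
Indeed, conjugation with $U_s$ gives $\Ad e^{irQ}(\M)\subset\M$ for all $r\ge0$, so the inclusion is half-sided modular.
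Since $\Delta_\N=e^{iQ}\Delta e^{-iQ}$, equation \eqref{eq:hsm} holds, and $Q$ is the generator.
\end{rem}

\begin{lemma}\label{lem:limit}
Let $\N_1\subset\N_2\subset\cdots$ be von Neumann algebras which generate $\N$.
Let $\Omega$ be cyclic for $\N_1$ and separating for $\N$.
Then $\Delta_{\N_l}^{is}\to\Delta_\N^{is}$ strongly for all $s\in\R$.
\end{lemma}

\begin{proof}
The closed quadratic form of $\Delta_{\N_l}$ is a restriction of that of $\Delta_\N$.
The form domains increase with $l$, and their union is a core by Kaplansky's density theorem.
The monotone convergence theorem for forms gives strong resolvent convergence.
Since $\Delta_\N$ is injective, the imaginary powers converge as well.
\end{proof}

\end{document}
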